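\documentclass[11pt]{amsart}
\usepackage{geometry,hyperref}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newcommand{\I}{\operatorname{i}}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\operatorname{e}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Rigid models without pseudoconvexity]{Rigid models of domains with non-compact automorphism group, without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A real hypersurface in $\C^n$ is called rigid if it is a graph $v=h(y)$ in suitable coordinates $y\in\C^{n-1}$, $w=u+\I v$ (see \cite{BRT}). The following rigid hypersurfaces serve as models. Fix positive integers $m_1,\dots,m_{n-1}$ and give $y_j$ the weight $1/m_j$. A real polynomial
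\[P(y)=\sum a_{\alpha\beta}\,y^\alpha\bar y^\beta\]
is \emph{balanced} if both $y^\alpha$ and $y^\beta$ have weight $1$ in each of its terms. If also $P>0$ away from the origin, the Cayley transform $y_j\mapsto (\frac{2}{w+\I})^{1/m_j}y_j$, $w\mapsto\frac{w-\I}{w+\I}$ identifies the two domains
\begin{equation}\label{models}
\Omega_P=\{v>P(y)\},\qquad D_P=\{|w|^2+P(y)<1\}.
\end{equation}
The second one is bounded and has a smooth real-analytic boundary. The translations of the first one show that the automorphism group is not compact.

In 1991 Stanton \cite{Sta} took up Rothschild's problem of recognising the rigid hypersurfaces in $\C^2$ that are equivalent to a homogeneous polynomial model. The remaining case, that of the sphere, was settled by Ezhov and Schmalz \cite{ES}. Both papers start from an infinitesimal automorphism and pass to coordinates in which it becomes $\partial/\partial w$. We use this point of view for the global counterpart of the problem: which smoothly bounded domains are equivalent to a model \eqref{models}? A conjecture that goes back to the work of Bedford and Pinchuk says that non-compactness of the automorphism group is the only condition (see \cite{IK}).

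Wong \cite{Wo} and Rosay \cite{Ro} proved that the domain is the ball if an orbit accumulates at a strictly pseudoconvex point. Bedford and Pinchuk confirmed the conjecture for pseudoconvex real-analytic domains in $\C^2$ \cite{BP88}, for pseudoconvex domains of finite type and Levi corank at most one \cite{BP91}, and for convex domains of finite type \cite{BP94}. Zimmer treated convex domains whose limit set meets two closed complex faces \cite{Z17}, and obtained a polynomial model for pseudoconvex domains of finite type with at least two limit points \cite{Z20}. Much less is known without pseudoconvexity. It was removed for real-analytic domains in $\C^2$ in \cite{BP98} (see \cite{Ve} for a local version), where it turns out to hold automatically. For $n\ge3$ it does not hold automatically, as the classification of the Reinhardt case in \cite{FIK} shows.

Our aim is to prove the conjecture for boundaries of finite type, with no condition on the sign of the Levi form. Theorem \ref{main} states:

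\smallskip
\emph{A bounded domain in $\C^n$ with smooth boundary of finite D'Angelo type has a non-compact automorphism group if and only if it is biholomorphic to one of the domains $D_P$. The biholomorphism extends to a diffeomorphism of the closures.}
\smallskip

Compact real-analytic hypersurfaces in $\C^n$ are of finite type \cite{DF,DA}. Hence this classifies all bounded real-analytic domains with non-compact automorphism group, in every dimension. We do not address the Greene--Krantz conjecture, which concerns boundary points of infinite type.

Like Bedford and Pinchuk, we first produce a translation field and then study it at a zero on the boundary. The usual tools for these two steps are tautness, estimates of invariant metrics and regularity of the Bergman projection, and they all rest on pseudoconvexity. Here the translation is obtained by an argument of H.~Cartan. We then show that its rigid equation $v=h(y)$ is a Hermitian form of finite rank, and that this property alone forces the balanced model at a zero of the field.

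The proof needs a regularity result that holds without finite type as well: \emph{on every smoothly bounded domain in $\C^n$ the identity component of the automorphism group acts smoothly on the closure} (Theorem \ref{reg}). Smooth extension of automorphisms is classical when the Bergman projection preserves smoothness up to the boundary \cite{BL}, but that condition can fail \cite{Ba}.

\section{Infinitesimal automorphisms at the boundary}

Let $D\subset\C^n$, $n\ge2$, be a bounded domain with $C^\infty$ boundary $M$, defining function $\rho$ and boundary distance $\delta$. In this section $M$ may have points of infinite type. We write $\partial_j=\partial/\partial z_j$ and $\rho_j=\partial_j\rho$. By the flow $\phi_t$ of a holomorphic vector field $X=\sum X_j\partial_j$ we mean that of $\dot z=X(z)$. According to H.~Cartan, $\Aut(D)$ is a Lie group, and its Lie algebra $\g$ consists of the fields whose flow exists in $D$ for all real times \cite[Ch.~9]{Na}.

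We begin with a growth estimate, which uses Bernstein's method for separately analytic functions.

\begin{prop}\label{growth}
Let $U'\Subset U\subset\C^n$ be open. Let $V$ be a holomorphic vector field on $D$ whose integral curves starting in $D\cap U$ exist in $D$ for $0\le t\le1$. Then $|V|\le C\delta^{-3}$ on $D\cap U'$. The constant depends on $V$ only through a bound for $V$ on a fixed compact subset of $D$.
\end{prop}

\begin{proof}
Fix a small $r>0$. A point $z\in D\cap U'$ with $\delta(z)<r/2$ lies in a complex normal disc $\Delta\subset D\cap U$ of radius $r$, at distance $r-\delta(z)$ from the centre. The concentric disc of radius $r/2$ lies in $\{\delta\ge r/2\}$. A bound for $V$ on $\{\delta\ge r/4\}$ gives $s\in(0,1]$ such that the flow starting in $\{\delta\ge r/2\}$ exists for complex $|t|<2s$. Expand the flow in Chebyshev polynomials,
\[\phi_t=\sum_{l\ge0} c_l\,\mathsf T_l(2t/s-1),\qquad 0\le t\le s.\]
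The $c_l$ are holomorphic on $\Delta$. Since $D$ is bounded, $|c_l|\le C$ on $\Delta$ and $|c_l|\le C2^{-l}$ on the smaller disc. The three circles theorem gives $|c_l(z)|\le C(1-\delta(z)/r)^l$. As $|\mathsf T_l'|\le l^2$ on $[-1,1]$, we obtain $|V(z)|\le\frac2s\sum l^2|c_l(z)|\le C\delta(z)^{-3}$.
\end{proof}

A holomorphic function $f$ with $\sup\delta^l|f|<\infty$ has a distribution boundary value, which depends continuously on $f$ in this norm. If the boundary value is smooth then $f$ is smooth up to $M$ (see \cite{Str}). Near $M$ put
\[N=\frac{\sum\bar\rho_j\partial_j}{\sum|\rho_j|^2},\qquad T=\I(N-\bar N),\qquad \Pi Y=Y-(Y\rho)N,\qquad L_j=\Pi\partial_j.\]
The $L_j$ span $T^{1,0}M$. The real field $T$ is tangent to $M$ and transversal to the complex tangent spaces. We need the following form of the reflection principle.

\begin{prop}\label{reflect}
Let $f_j$ be holomorphic on $D\cap U$ with $|f_j|\le A\delta^{-3}$, and let $a_j\in C^\infty(M\cap U)$. If the distribution $\sum a_jf_j$ on $M\cap U$ is real then it is smooth. Its derivatives are locally bounded in terms of $A$ and of bounds for the $a_j$ and their derivatives.
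\end{prop}

\begin{proof}
The boundary values are annihilated by the $\bar L_k$. So their wave front sets lie in the characteristic set, where $\langle\xi,T\rangle\ne0$. Let $x$ be local coordinates on $M$ and $\chi$ a cut-off function. Extend them into $D$ so that $\bar N\tilde x$ and ${}^t\!\bar N\tilde\chi$ vanish to infinite order on $M$, with $\tilde\chi$ supported near $M$. Then $\Im\tilde x=-\frac{\rho}2Tx+O(\rho^2)$. For $\langle\xi,T\rangle\le-c|\xi|$ this gives $|\e^{-\I\xi\tilde x}|\le\e^{-c'|\xi|\delta}$. Since $\bar Nf_j=0$, Green's formula expresses $\langle f_j,\chi\e^{-\I\xi x}\rangle$ as an integral over $D$ whose integrand is $O(|\xi|\delta^l\e^{-c'|\xi|\delta})$ for every $l$. This integral decreases rapidly in $\xi$.

Thus the wave front set of $\sum a_jf_j$ lies in $\{\langle\xi,T\rangle>0\}$. For a real distribution it is symmetric under $\xi\mapsto-\xi$, so it is empty. All estimates used are uniform in the stated data.
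\end{proof}

This will control the normal component of a field. For the other components we use Kohn's weights \cite{Ko}. Let $\varphi=\kappa|z|^2$ with $\kappa\ge1$, and let $\|\cdot\|_\kappa$ be the norm of $L^2(M,\e^\varphi d\sigma)$. For a smooth section $Y=\sum Y_j\partial_j$ of $T^{1,0}M$ put $\bar\partial_bY=(\bar L_kY_j)_{j,k}$ and
\begin{equation}\label{levi}
(\mathcal LY)_k=\sum_jY_j\,\bar L_k\rho_j=-\sum_j\rho_j\,\bar L_kY_j.
\end{equation}
Thus $\mathcal LY$ is the Levi form applied to $Y$. Let $\nabla$ denote differentiation of components and let $Y'=\nabla_{\bar Y}Y$. Then $|Y'\rho|\le C|\mathcal LY||Y|$ and $\bar Y(Y\varphi)=\kappa|Y|^2+Y'\varphi$. With $\dv$ the divergence on $M$, two integrations by parts give
\begin{align*}
0\ge-\|\dv Y+Y\varphi\|_\kappa^2&=\int_M\big(\bar Y\dv Y+\kappa|Y|^2+Y'\varphi\big)\e^\varphi d\sigma\\
&=\int_M\big(\bar Y\dv Y-\dv\Pi Y'+\kappa|Y|^2+(Y'\rho)N\varphi\big)\e^\varphi d\sigma.
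\end{align*}
Write $Y=\sum u_je_j$ in a local frame of $T^{1,0}M$ with Levi matrix $\ell_{jk}$. Then
\[\bar Y\dv Y-\dv\Pi Y'=\sum_{j,k}\bar u_k\big([\bar e_k,e_j]-\Pi\nabla_{\bar e_k}e_j\big)u_j+O(|Y|^2+|\bar\partial_bY|^2).\]
The vector field in parentheses equals $\I\ell_{jk}T$ modulo $T^{0,1}M$. Therefore
\begin{equation}\label{est}
\kappa\|Y\|_\kappa^2\le C\big(\|Y\|_\kappa^2+\|\bar\partial_bY\|_\kappa^2+\|T\mathcal LY\|_\kappa^2+\kappa^2\|\mathcal LY\|_\kappa^2\big)
\end{equation}
with $C$ independent of $\kappa$. By density, \eqref{est} holds for sections of class $H^1$. Notice that the sign of the Levi form has played no role.

\begin{theo}\label{reg}
Let $D\subset\C^n$ be any bounded domain with $C^\infty$ boundary. Every $X\in\g$ is smooth on $\overline D$ and satisfies $\Re X\rho=0$ on $M$. Consequently the identity component of $\Aut(D)$ acts smoothly on $\overline D$.
\end{theo}

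\begin{proof}
By Proposition \ref{growth}, $|X|\le C\delta^{-3}$. We first show that $\Re X\rho=0$ on $M$ as a distribution. For holomorphic polynomials $g,h$ put $g_t=(g\circ\phi_t)\det d\phi_t$, and likewise $h_t$. A change of variables gives
\begin{equation}\label{unitary}
\int_Dg_t\,\bar h=\int_Dg\,\overline{h_{-t}}.
\end{equation}
The $t$-derivative of $g_t$ at $0$ is $\dot g=\sum\partial_j(gX_j)$, and $|g_t-g|\le C|t|\delta^{-n-4}$. For $|t|\le c\delta(z)^4$ this bound holds because the flow stays within $\delta(z)/2$ of $z$. For larger $|t|$ it follows from $|g_t|\le C\delta^{-n}$.

By Bell's lemma \cite{Be} there are $a_j\in C^\infty(\overline D)$ vanishing on $M$ such that $\hat h=h-\sum\partial_ja_j$ is $O(\delta^{n+4})$. For holomorphic $f=O(\delta^{-n-4})$, Stokes' formula and the existence of boundary values give $\int_Df\,\overline{\hat h}=\lim_{\varepsilon\to0}\int_{\rho<-\varepsilon}f\bar h$. So we may replace $h$ by $\hat h$ on the left of \eqref{unitary} and differentiate at $t=0$ by dominated convergence. The result is
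\[\lim_{\varepsilon\to0}\int_{\rho<-\varepsilon}\dot g\,\bar h=\big\langle X\rho,\,g\bar h/|\nabla\rho|\big\rangle.\]
The right side is treated in the same way, and we find $\langle\Re X\rho,g\bar h/|\nabla\rho|\rangle=0$. The products $g\bar h$ span a dense subspace of $C^\infty(M)$, so $\Re X\rho=0$. By Proposition \ref{reflect}, $X\rho$ is smooth on $M$.

Now $Y=\Pi X$ is a distribution section of $T^{1,0}M$ with $\bar\partial_bY$ smooth. By \eqref{levi}, $\mathcal LY$ is smooth too. We show that $Y\in H^{s-1}$ implies $Y\in H^s$. Let $\Delta\ge0$ be the Laplacian of $M$ and
\[\Lambda_\varepsilon=(1+\Delta)^{s/2}(1+\varepsilon\Delta)^{-1},\qquad Y_\varepsilon=\Lambda_\varepsilon Y\in H^1(M,\C^n),\qquad 0<\varepsilon\le1.\]
The $Y_\varepsilon$ are bounded in $H^{-1}$. For a matrix differential operator $B$ of order $l$, the operators $[B,\Lambda_\varepsilon]\Lambda_\varepsilon^{-1}$ form a bounded family of pseudodifferential operators of order $l-1$. Taking $B=\Pi$ and $B=\mathcal L\Pi$, we see that $\Pi Y_\varepsilon-Y_\varepsilon$ and $\mathcal L\Pi Y_\varepsilon$ are bounded in $L^2$. For $B=\bar\partial_b\Pi$ and $B=T\mathcal L\Pi$ the distribution $BY$ is smooth, and hence
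\[\|BY_\varepsilon\|_\kappa\le C\|Y_\varepsilon\|_\kappa+C_\kappa.\]
Here $C$ does not depend on $\kappa$, because the commutator of $\e^{\varphi/2}$ with an operator of order $0$ has order $-1$. Inequality \eqref{est} for $\Pi Y_\varepsilon$ now gives $\kappa\|Y_\varepsilon\|_\kappa^2\le C\|Y_\varepsilon\|_\kappa^2+C_\kappa$. For a fixed large $\kappa$ this bounds $Y_\varepsilon$ in $L^2$, so $Y\in H^s$.

Thus $X$ is smooth on $M$, hence on $\overline D$. The last assertion follows by composing the flows of a basis of $\g$.
\end{proof}

\section{The limit translation}

From now on $M$ is of finite type and $\Aut(D)$ is not compact. Call a sequence $f_k\in\Aut(D)$ divergent if it leaves every compact subset of $\Aut(D)$. Then the inverses diverge too, and by Cartan's theorem all limit mappings send $D$ into $M$ \cite[Ch.~5]{Na}. Since $M$ contains no complex curves, a subsequence converges locally uniformly to a constant $p\in M$.

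Choose a constant vector field $\nu$ with $\nu\rho(p)=\I/2$. For each $c>0$ there is $\varepsilon>0$ such that
\begin{equation}\label{cone}
\zeta+t\nu\in D\quad\text{if}\quad\zeta\in D,\quad|\zeta-p|<\varepsilon,\quad|t|<\varepsilon,\quad\Im t\ge c|t|.
\end{equation}
We pull these translations back by $f_k$. The compactness argument below is adapted from Cartan's proof that $\Aut(D)$ is a Lie group.

\begin{prop}\label{flow}
There are positive numbers $\lambda_k\to0$ such that a subsequence of $V_k=\lambda_kf_k^*\nu$ converges locally uniformly to a non-zero field $X\in\g$. The flow of $X$ exists in $D$ for all complex $t$ with $\Im t\ge0$.
\end{prop}

\begin{proof}
Fix a ball $B\Subset D$ and define $\lambda_k$ by $\max_{\overline B}|V_k|=1$. Let $K\subset D$ be compact and $0<3r<\operatorname{dist}(K,M)$. Denote by $K'$ the closed $2r$-neighbourhood of $K$, and put $F_k(z,s)=f_k^{-1}(f_k(z)+\I s\nu)$. For each fixed small $s>0$ these points tend to $M$. So for large $k$ there is a least $s_k>0$ with $\max_{K'}|F_k(z,s_k)-z|=r$, and $s_k\to0$. By Cauchy's estimate $\|d_zF_k-\operatorname{id}\|\le\frac12$ on $K$ for $0\le s\le s_k$. Integrating $\partial_sF_k=\I\,d_zF_k\cdot f_k^*\nu(z)$ we get
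\[s_k|V_k|\le2r\lambda_k\quad\text{on }K.\]
If $s_k/\lambda_k\to0$ along a subsequence, then $F_k(\cdot,s_k)$ tends to the identity on $B$. These mappings are uniformly bounded and eventually defined on any compact subset of $D$. By Vitali's theorem they tend to the identity on $K'$, contrary to the choice of $s_k$. Hence $\lambda_k\le Cs_k\to0$ and the $V_k$ are bounded on $K$. A subsequence converges on $D$ to some $X\ne0$.

By \eqref{cone} the flows $f_k^{-1}(f_k(z)+\lambda_kt\nu)$ of the $V_k$ are eventually defined on any compact subset of $D\times\{\Im t>0\}$. A subsequence converges to a holomorphic mapping $\phi_t(z)$ into $\overline D$, which agrees with the local flow of $X$ for small $t$. By Hurwitz's theorem $\det d\phi_t$ has no zeros. So $\phi_t$ is open and maps $D$ into the interior of $\overline D$, which is $D$. In the limit, $\partial_t\phi_t=X\circ\phi_t$.

For small real $t$ the mappings $\phi_{t+\I s}$ converge on $B$ as $s\downarrow0$, hence on $D$. The same argument shows that the limit $\phi_t$ maps $D$ into $D$. The group law holds on a ball for small $t$, hence everywhere. So we obtain a one-parameter group of automorphisms with generator $X$.
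\end{proof}

By Theorem \ref{reg} the field $X$ is smooth on $\overline D$.

\begin{prop}\label{zero}
The field $X$ has a zero $q\in M$, and its Taylor series at $q$ is not zero.
\end{prop}

\begin{proof}
The function $t\mapsto\phi_t(z)$ is bounded on the upper half-plane, so $X(\phi_{\I s}(z))\to0$ as $s\to\infty$. Thus $X$ has a zero in $\overline D$. If there were none on $M$, the zero set would be a compact analytic subset of $D$, hence finite. But an isolated zero persists under approximation, and the $V_k$ have no zeros. So $X(q)=0$ for some $q\in M$.

Suppose that $X$ vanishes to infinite order at $q$. Take a ball $B_0\subset D$ that touches $M$ at $q$, and in it a non-tangential open cone with vertex $q$. For $z$ in the cone and close to $q$, put $s=|z-q|^{-2n}$. The flow starting at $z$ stays in $D$ for complex $|t|\le2s$. Hence $t\mapsto\phi_t(z)=\phi_{t+2\I s}(\phi_{-2\I s}(z))$ is bounded and holomorphic for $\Im t>-2s$. For $\chi\in C_c^\infty(0,\infty)$ consider the bounded holomorphic mapping
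\[G(z)=\int_{\mathbb R}\phi_t(z)\hat\chi(t)\,dt,\qquad\hat\chi(t)=\int\chi(\xi)\e^{-\I t\xi}d\xi.\]
Moving the contour to $\Im t=-s$ gives $\log|G(z)|\le C-c|z-q|^{-2n}$ in the cone. So $\log|G|$ is not integrable on $B_0$, which forces $G\equiv0$.

Thus the bounded function $t\mapsto\phi_t(z)$ on $\mathbb R$ has no positive frequencies. It has no negative ones either, since it extends boundedly to the upper half-plane. It is therefore constant for each $z$, contrary to $X\ne0$.
\end{proof}

\section{The rank of the rigid equation}

At a point of $M$ where $b=1/X\rho$ is defined, there is a unique formal series $\tau$ that is divisible by $\rho$ and satisfies $X\tau=\I/2$. It is
\begin{equation}\label{tau}
\tau=-\frac{\I}2\sum_{l\ge1}\frac{(-\rho)^l}{l!}\,(bX)^{l-1}b.
\end{equation}
In formal coordinates with $X=\partial/\partial w$ the hypersurface is rigid and $\tau=h(y)-v$. We call $\tau$ the \emph{rigid defining function} of $X$. Its \emph{rank} is the rank of the infinite matrix $(\partial^\alpha\bar\partial^\beta\tau)_{\alpha,\beta}$ at the point.

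To bound the rank we must know that automorphisms contract at a polynomial rate. Let $R=\C[[z]]$, with maximal ideal $\m$, and let $\bar R=\C[[\bar z]]$. A formal curve is a non-zero element $\gamma\in(s\C[[s]])^n$. Every ideal of infinite codimension in $R$ vanishes on a formal curve, as one sees by normalising a one-dimensional integral quotient. Finite type implies that the Taylor series of $\rho$ at any point of $M$ satisfies
\begin{equation}\label{ft}
\rho\big(\gamma(s),\overline{\gamma(s)}\big)\not\equiv0\quad\text{for every formal curve }\gamma,
\end{equation}
because otherwise the truncations of $\gamma$ would have unbounded order of contact. The next proof is in the spirit of D'Angelo's proof that finite type is an open condition \cite{DA}.

\begin{prop}\label{disc}
There are $\theta,C>0$ such that every holomorphic mapping $F$ of the unit disc into $D$ satisfies $|F'(0)|\le C\sup|\rho\circ F|^\theta$.
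\end{prop}

\begin{proof}
Otherwise there are $F_k$ with $\varepsilon_k=\sup|\rho\circ F_k|\to0$ and $|F_k'(0)|\ge\varepsilon_k^{1/k}$. We may assume that $F_k(0)\to0\in M$. The functions $\rho\circ F_k$ are bounded in every $C^l$ norm on a smaller disc. By interpolation, each of their derivatives at $0$ is $O(\varepsilon_k^{1/2})$.

Fix $l$. Substitution of $F_k-F_k(0)$ defines a homomorphism $A_k:R/\m^l\to\C[s]/(s^l)$. Using the powers of a suitable coordinate, we see that $A_k$ has a right inverse of norm at most $C_l|F_k'(0)|^{-C_l}$. Regard the Taylor series $\rho^{(k)}$ of $\rho$ at $F_k(0)$ as an element of $R/\m^l\otimes\bar R/\bar\m^l$. Then $(A_k\otimes\bar A_k)\rho^{(k)}=O(\varepsilon_k^{1/2})$, so the distance from $\rho^{(k)}$ to the kernel of $A_k\otimes\bar A_k$ tends to $0$.

Along a diagonal subsequence the kernels of the $A_k$ converge for each $l$. The limits define a decreasing sequence of ideals $I_l\subset R$ of codimension $l$, and the Taylor series of $\rho$ at $0$ vanishes in $R/I_l\otimes\bar R/\bar I_l$. The ideal $I=\bigcap I_l$ vanishes on a formal curve $\gamma$. By Chevalley's lemma on complete local rings, for each $j$ we have $I_l\subset I+\m^j$ when $l$ is large. Hence $\rho(\gamma,\bar\gamma)\equiv0$, contrary to \eqref{ft}.
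\end{proof}

Theorem \ref{reg} lets us carry interior estimates to the boundary. Extend the fields $Y\in\g$ to smooth fields with compact support in $\C^n$, linearly in $Y$. Let $\psi^Y_s$ be the flow of $\dot z=\I Y(z)$ for real $s$. For $f\in\Aut(D)$ we have
\begin{equation}\label{conj}
f=\psi_{-s}^{f_*Y}\circ f\circ\psi_s^Y
\end{equation}
at every point of $D$ whose trajectory stays in $D$ up to time $s$. The right side is smooth wherever $\psi^Y_s$ takes values in $D$.

\begin{prop}\label{rank}
The divergent sequence in Proposition \ref{flow} can be chosen so that the rank of the rigid defining function of $X$ is bounded on a dense subset of $M$.
\end{prop}

\begin{proof}
By Proposition \ref{flow} there is a non-zero $Y\in\g$. Take any divergent sequence $f_k$. If $f_{k*}Y$ is bounded in $\g$, put $Y_k=Y$. If not, pass to a subsequence on which it tends to infinity, put $Y_k=f_{k*}Y/\|f_{k*}Y\|$ and replace $f_k$ by $f_k^{-1}$. In both cases we may assume that
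\[Y_k\to Y_\infty\ne0\quad\text{and}\quad f_{k*}Y_k\text{ is bounded in }\g.\]
Since $\dim\g<\infty$, these statements hold in $C^\infty(\overline D)$. Let $p,\nu,\lambda_k,V_k,X$ belong to this sequence $f_k$.

Levi non-degenerate points are dense in $M$. Otherwise the Levi form would have constant positive nullity on an open set, which would be foliated by complex manifolds \cite{Fr}. Near a non-degenerate point, the boundary values of a holomorphic field $V$ are determined by the linear system
\begin{equation}\label{system}
\sum_jV_j\rho_j=V\rho,\qquad\sum_jV_j\,\bar L_l\rho_j=\bar L_l(V\rho),\quad l=1,\dots,n.
\end{equation}
In particular, by boundary uniqueness, neither $X\rho$ nor $Y_\infty\rho$ vanishes on an open subset of $M$. So the non-degenerate points $x$ with $X\rho(x)\ne0$ and $Y_\infty\rho(x)\ne0$ are dense. Fix such a point.

The flow $\psi^{Y_\infty}_s$ is transversal to $M$ at $x$. Choose a small $s\neq0$ of the appropriate sign and then a small ball $U$ about $x$. For large $k$, formula \eqref{conj} holds for $f_k,Y_k$ on $D\cap U$, and $\psi_s^{Y_k}(U)$ lies in a fixed compact set $K\subset D$ on which $X\ne0$. Cauchy's estimate for $f_k^{-1}$ gives $\delta(f_k(z))|V_k(z)|\le C\lambda_k$. So $|\rho\circ f_k|\le C\lambda_k$ near $K$, and $|df_k|\le C\lambda_k^\theta$ near $K$ by Proposition \ref{disc}. Now \eqref{conj} shows that $f_k$ extends to a diffeomorphism on $U$, which takes $M\cap U$ into $M$, and that for each $l$
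\begin{equation}\label{small}
\|df_k\|_{C^l(\overline D\cap U)}\le C_l\lambda_k^\theta.
\end{equation}
In particular $f_k\to p$ in $C^\infty(\overline D\cap U)$, and each $V_k$ is smooth on $\overline D\cap U$.

The real functions $\tau_k=\lambda_k^{-1}\rho\circ f_k$ are defining functions of $M\cap U$, and
\[V_k\tau_k=\sigma_k,\qquad\text{where }\sigma_k=(\nu\rho)\circ f_k\to\I/2\text{ in }C^\infty.\]
Hence $V_k\rho/\sigma_k$ is real on $M\cap U$. By \eqref{cone}, Proposition \ref{growth} applies to $\I V_k$ and gives $|V_k|\le C\delta^{-3}$ near $x$, uniformly in $k$. By Proposition \ref{reflect} and \eqref{system}, the restrictions $V_k|_M$ are bounded in $C^\infty$ near $x$. They converge to $X|_M$ as distributions, since $\delta^4|V_k-X|\to0$ uniformly near $x$. So they converge in $C^\infty$. On holomorphic functions $\partial_j$ agrees with the tangential field $\partial_j-\rho_j\bar N$. Therefore all jets of $V_k$ at $x$ converge to those of $X$.

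The Taylor series of $\tau_k$ at $x$ is $-\sum_{l\ge1}\frac{(-\rho)^l}{l!}(b_kV_k)^{l-1}(b_k\sigma_k)$, where $b_k=1/V_k\rho$. So its coefficients converge to those of $\tau$.

Finally fix an integer $d>1/\theta$. Let $\tilde\tau_k$ be obtained from $\tau_k=\lambda_k^{-1}\rho\circ f_k$ by replacing $\rho$ with its Taylor polynomial of degree $d$ at $f_k(x)$. By \eqref{small}, each Taylor coefficient of $\tau_k-\tilde\tau_k$ at $x$ is $O(\lambda_k^{(d+1)\theta-1})$ and tends to $0$. The function $\tilde\tau_k$ is a sum of at most $\binom{n+d}{n}$ products of a holomorphic and an antiholomorphic function. So the rank of its coefficient matrix is at most this number, which does not depend on $x$. The same bound holds for the limit $\tau$.
\end{proof}

\section{Formal normalisation}

This section is algebraic. Let $\rho\in S=\C[[z,\bar z]]$ be real, with $\rho(0)=0$ and $\rho_n(0)\ne0$, and assume \eqref{ft}. The ideal $(\rho)$ is generated by $\bar z_n-\sum_\beta\Theta_\beta(z)\bar z'^\beta$, where $z=(z',z_n)$. So
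\[\OO=S/(\rho)=R[[\bar z']]=\bar R[[z']].\]

We will use the following observation twice. Let $g_i\in\m$ be series that do not all vanish on one formal curve. Then $R$ is integral over the ring of power series in finitely many of them. In characteristic zero, a derivation of an integral domain that kills a subring kills everything algebraic over it. Hence, for a prime ideal $\mathfrak p\subset R$ and a formal holomorphic field $Y$,
\begin{equation}\label{deriv}
Y\mathfrak p\subset\mathfrak p\ \text{ and all }\ Yg_i\in\mathfrak p\quad\Longrightarrow\quad Y\equiv0\mod\mathfrak p.
\end{equation}
Part (b) of the next statement rests on essential finiteness in the sense of \cite{BJT}.

\begin{prop}\label{primes}
(a) A prime $g\in R$ remains prime in $\OO$ and divides no non-zero element of $\bar R$ there.

(b) Let $g\in R$ be prime or zero. If $Yg\in(g)$ and $Y\rho\in(g,\rho)$, then $Y\equiv0\bmod g$.
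\end{prop}

\begin{proof}
(a) The ring $\OO/(g)=(R/(g))[[\bar z']]$ is a domain. If the second claim fails, $g$ is associated in $\OO$ with a prime $\bar h\in\bar R$. Putting $\bar z=0$ shows that $g$ is associated in $R$ with $\rho(z,0)$. Likewise $\bar h$ is associated with $\rho(0,\bar z)$. So $\rho(0,\bar z)=a\rho(z,0)+b\rho$ in $S$, and the linear terms give $b(0)=1$. Then any formal curve in $\{\rho(z,0)=0\}$ violates \eqref{ft}.

(b) The hypothesis means that $Y\Theta_\beta\in(g)$ for all $\beta$. By \eqref{deriv} it suffices to exclude a formal curve $\gamma$ on which all $\Theta_\beta$ are constant. For such a curve, $\rho(\gamma(s),\bar z)$ is a unit times $\rho(0,\bar z)$. This gives $\rho(\gamma,0)=0$, then $\rho(0,\bar\gamma)=0$ by reality, and then $\rho(\gamma,\bar\gamma)=0$, which is impossible.
\end{proof}

Let $X\ne0$ be a formal holomorphic field with $(X+\bar X)\rho\in(\rho)$. Let $\hat S$ be the completion of the localisation $S_{(\rho)}$. It is a discrete valuation ring that contains the fraction fields $\K$ and $\bar\K$ of $R$ and $\bar R$. By (b), $X\rho$ is a unit of $\hat S$. So \eqref{tau} defines the unique $\tau\in\rho\hat S$ with $X\tau=\I/2$, even when $X(0)=0$. The element $(X+\bar X)\tau\in\rho\hat S$ is killed by $X$ and hence is zero. By uniqueness, $\tau$ is real. We say that $\tau$ has \emph{finite rank} if the matrix $(\partial^\alpha\bar\partial^\beta\tau\bmod\rho)$ has finite rank over the fraction field of $\OO$.

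\begin{prop}\label{mero}
If $\tau$ has finite rank then it lies in $\K\otimes_\C\bar\K\subset\hat S$.
\end{prop}

\begin{proof}
First note that an element of $\hat S$ killed by all $\bar\partial_k$ lies in $\K$. Its residue lies in the fraction field of $\K[[\bar z']]$ and is killed by $\partial/\partial\bar z'$, so it belongs to $\K$. After subtracting the residue we have an element of $\rho\hat S$ killed by $\bar\partial_n$, and this is zero.

Let $r$ be the rank, and choose an $r\times r$ submatrix $H=(\partial^{\alpha_i}\bar\partial^{\beta_j}\tau)$ that is invertible over $\hat S$. The minors of order $r+1$ generate an ideal that lies in $\rho\hat S$ and is stable under $\partial_n$, so they vanish. Thus each row of the infinite matrix is a unique combination of the rows $\alpha_i$. Applying $\bar\partial_k$ to such a relation shows that its coefficients lie in $\K$. In the same way, each column is a $\bar\K$-combination of the columns $\beta_j$. Therefore
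\[\partial_kH=A_kH,\qquad\bar\partial_kH=HB_k,\qquad\tau=aHb,\]
where the matrices $A_k$ and the row $a$ have entries in $\K$, and the $B_k$ and the column $b$ have entries in $\bar\K$. On rows $c\in\K^r$ put $\nabla_kc=\partial_kc+cA_k$. These operators commute, since $\partial_k(cH)=(\nabla_kc)H$.

For a prime $g\in R$, the localisation $\OO_{(g)}$ meets $\K$ in $R_{(g)}$, and it contains $\bar\K$ by Proposition \ref{primes}(a). Consider the $R$-module
\[\Gamma=\{c\in\K^r:\ cH\bmod\rho\text{ has entries in }\OO_{(g)}\text{ for every prime }g\in R\}.\]
Only finitely many primes $g$ occur in the denominators of $H^{\pm1}\bmod\rho$. So $hR^r\subset\Gamma\subset h^{-1}R^r$ for some non-zero $h\in R$, and $\Gamma$ is finitely generated. The derivation $\partial_k-(\rho_k/\bar\rho_n)\bar\partial_n$ kills $\rho$ and thus acts on each $\OO_{(g)}$. It sends $cH$ to $(\nabla_kc)H-(\rho_k/\bar\rho_n)cHB_n$. Hence $\nabla_k\Gamma\subset\Gamma$.

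We finish with the usual argument for formal flat connections \cite[Prop.~8.9]{Ka}. For $c\in\Gamma$ the series $\sum_\alpha\frac{(-z)^\alpha}{\alpha!}\nabla^\alpha c$ converges in $\Gamma$, is killed by all $\nabla_k$, and is congruent to $c$ modulo $\m\Gamma$. By Nakayama's lemma such rows generate $\Gamma$. So there is $G\in GL_r(\K)$ with $\partial_k(GH)=0$ for all $k$. Then $GH$ has entries in $\bar\K$, and $\tau=(aG^{-1})(GHb)$.
\end{proof}

We can now recognise the balanced models.

\begin{theo}\label{formal}
Let $\rho$ satisfy \eqref{ft}. Let $X\ne0$ be a formal holomorphic field with $(X+\bar X)\rho\in(\rho)$ and $X(0)=0$, whose rigid defining function has finite rank. Then there are formal coordinates $(Z,W)$, positive integers $m_j$, a balanced polynomial $P$ and a real unit $\mu$ such that
\begin{equation}\label{nf}
\rho=\mu\cdot\big(P(Z)-\Im W\big),\qquad X=W^2\frac{\partial}{\partial W}+\sum_{j=1}^{n-1}\frac{WZ_j}{m_j}\frac{\partial}{\partial Z_j}.
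\end{equation}
\end{theo}

\begin{proof}
By Proposition \ref{mero}, $\tau=\sum h_{jk}f_j\bar f_k$, where the $f_j$ form a basis of a finite-dimensional space $\mathcal V\subset\K$ and $(h_{jk})$ is an invertible Hermitian matrix. The equation $X\tau=\I/2$ shows that $1\in\mathcal V$ and that the $Xf_j$ are constants, not all zero. Thus
\begin{equation}\label{split}
\mathcal V=\C w\oplus\mathcal V_0,\qquad Xw=1,\qquad X\mathcal V_0=0,\qquad\tau+\Im w\in\mathcal V_0\otimes\bar{\mathcal V}_0.
\end{equation}
Let $F\in R$ be the least common denominator of $\mathcal V$. Then $\hat\rho=F\bar F\tau$ lies in $S$, and $\hat\rho=a\rho$ with a real $a\in S$.

We claim that $F$ divides $X$. Let $g$ be a prime factor of $F$ of multiplicity $k$, and write $X=g^lY$ with $Y\not\equiv0\bmod g$. Some $f\in\mathcal V_0$ has a pole along $g$. Otherwise $g\nmid Fw$ and $\hat\rho\equiv\frac{\I}2(Fw)\bar F\bmod g$. This is non-zero in $\OO/(g)$ by Proposition \ref{primes}(a), although $\hat\rho=0$ in $\OO$. The equation $Yf=0$ now implies $Yg\in(g)$, so that $YF/F\in R_{(g)}$.

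Suppose that $l<k$. Then the last term of
\[Y\hat\rho=\frac{YF}F\,\hat\rho+\frac{\I}2\,g^{-l}F\bar F\]
is divisible by $g$. Moreover $\hat\rho\not\equiv0\bmod g$, because $(h_{jk})$ is invertible and some $Ff_j$ is not divisible by $g$. The localisation of $S/(g)$ at the prime $\rho$ is a discrete valuation ring on which $Y$ acts. In this ring $\hat\rho$ is a unit times a positive power of $\rho$, and it divides $Y\hat\rho$. Hence $Y\rho\in(g,\rho)$, which contradicts Proposition \ref{primes}(b). This proves the claim.

So $X=FE$ with a formal holomorphic field $E$. Since $Eg\in(g)$ for each prime factor $g$ of $F$, we have $EF=\lambda F$ with $\lambda\in R$. Then
\begin{equation}\label{euler}
E\hat\rho=\lambda\hat\rho+\tfrac{\I}2\bar F,\qquad E(Fw)=\lambda Fw+1.
\end{equation}
In $\OO$ the first equation reads $aE\rho=\frac{\I}2\bar F$. So $a$ divides $\bar F$ in $\OO$, and by reality it divides $F$. By Proposition \ref{primes}(a) it is a unit. From $X(0)=0$ we get $\frac{\I}2|F(0)|^2=X\hat\rho(0)=0$.

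Next, $E(0)=0$. Otherwise let $\gamma$ be the formal integral curve of $E$ through $0$. Then $F\circ\gamma=0$, because $EF=\lambda F$. By \eqref{euler} and its conjugate, $\hat\rho(\gamma,\bar\gamma)$ satisfies homogeneous linear differential equations in $s$ and in $\bar s$. It therefore vanishes, contrary to \eqref{ft}.

The second equation in \eqref{euler}, evaluated at $0$, now shows that $Fw$ is a unit. Since $F$ was determined only up to a unit, we may take $F=W:=-1/w$. Then $XW=W^2$ and $\lambda=1$. So $E$ acts as the identity on $W\mathcal V_0$, and in particular $W\mathcal V_0\subset\m$. By \eqref{split},
\[\hat\rho+\Im W\in W\mathcal V_0\otimes\overline{W\mathcal V_0}.\]
It follows that $dW(0)\ne0$. As $W\in W\mathcal V_0$, it also follows from \eqref{ft} that the elements of $W\mathcal V_0$ do not all vanish on one formal curve.

The nilpotent part in the Jordan decomposition of the formal field $E$ kills $W\mathcal V_0$. It is therefore zero, by \eqref{deriv} with $\mathfrak p=0$. So $E$ is semisimple, and $W$ can be completed to coordinates $(Z,W)$ that are eigenfunctions of $E$. Some element of $W\mathcal V_0$ does not vanish on the $Z_j$-axis and thus contains a pure power $Z_j^{m_j}$. Hence $EZ_j=Z_j/m_j$. Every element of $W\mathcal V_0$ is then a polynomial of weight $1$ in $Z$ plus a constant multiple of $W$. Consequently
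\[\hat\rho=P(Z)-\Im W+|W|^2\Re f\]
with $P$ balanced and $f\in\mathcal V_0$. To remove the last term put $\omega=1+\I Wf$, and replace $W$ by $W/\omega$ and $Z_j$ by $Z_j\omega^{-1/m_j}$. This replaces $w$ by $w-\I f$ and leaves the first integrals $Z_j^{m_j}/W$ unchanged. So $X$ keeps its form, and $\hat\rho/|\omega|^2$ becomes $P(Z)-\Im W$.
\end{proof}

The rank condition cannot be dropped. The dilation $W\partial_W+\frac12Z\partial_Z$ of the Heisenberg sphere vanishes at $0$ and is not of the form \eqref{nf}. Its rigid equation is $\sin v=|y|^2$, one of the rigid spheres in \cite{Sta,ES}, and $\arcsin|y|^2$ has infinite rank.

\section{The mapping onto the model}

It remains to pass from the formal coordinates to a biholomorphism. Along the orbits that tend to $q$ the error made by truncating these coordinates is integrable, so the flow removes it.

\begin{theo}\label{main}
Let $D\subset\C^n$, $n\ge2$, be a bounded domain whose boundary is real-analytic or, more generally, $C^\infty$ and of finite D'Angelo type. Then $\Aut(D)$ is non-compact if and only if $D$ is biholomorphic to
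\[D_P=\{|w|^2+P(y)<1\}\]
for a balanced polynomial $P$ that is positive away from the origin. The biholomorphism extends to a diffeomorphism of the closures.
\end{theo}

\begin{proof}
We have seen that $\Aut(D_P)$ is not compact. Conversely, let $\Aut(D)$ be non-compact. Take $X$ as in Proposition \ref{rank} and its zero $q$ as in Proposition \ref{zero}. By \eqref{tau}, each minor of $(\partial^\alpha\bar\partial^\beta\tau)$ is given, modulo $\rho$, by a universal polynomial in the derivatives of $X$ and $\rho$, divided by a power of $X\rho$. For the minors of a fixed large order, the numerators vanish on a dense subset of $M$. So they vanish on $M$, and their Taylor series at $q$ are divisible by $\rho$. Thus Theorem \ref{formal} applies at $q$.

The normal form \eqref{nf} gives $X\rho\equiv\frac{\I}2\mu|W|^2\bmod\rho$. We have $\Im X\rho\ge0$ on $M$, since $\phi_{\I s}(D)\subset D$ for $s>0$. Hence $\mu(0)>0$. Let $m=\max m_j$. Truncating the formal coordinates and $\mu$, we obtain holomorphic coordinates $x=(Z,W)$ centred at $q$ in which
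\begin{equation}\label{trunc}
\rho=\mu\cdot\big(P(Z)-\Im W\big)+O(|x|^{10m}),\qquad X=X^0+O(|x|^{10m}).
\end{equation}
Here $X^0$ is the polynomial field in \eqref{nf}, and the second estimate holds on $\overline D$.

For large real $t$, the curves
\[\iota_t(y,w)=\Big(\frac{y_1}{(w+t)^{1/m_1}},\dots,\frac{y_{n-1}}{(w+t)^{1/m_{n-1}}},\ \frac{-1}{w+t}\Big)\]
are integral curves of $X^0$. On bounded sets $|\iota_t|=O(t^{-1/m})$ and
\begin{equation}\label{rhoiota}
t^2\rho\circ\iota_t\to\mu(0)\big(P(y)-v\big).
\end{equation}
So $\iota_t$ eventually maps any compact subset of $\Omega_P=\{v>P(y)\}$ into $D$. Since $\|(d\iota_t)^{-1}\|=O(t^2)$, the holomorphic fields $Q_t=\iota_t^*(X-X^0)$ are $O(t^{-8})$ on such subsets, and so are their first derivatives. On each relatively compact open subset of $\Omega_P$ the equation
\[\eta_t=\operatorname{id}-\int_t^\infty Q_s\circ\eta_s\,ds\]
therefore has, for large $t$, a unique solution close to the identity. This solution is holomorphic and injective, and tends to the identity. The curves $t\mapsto\iota_t\circ\eta_t$ are integral curves of $X$ in $D$. Hence
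\[\Phi=\phi_{-t}\circ\iota_t\circ\eta_t\]
does not depend on $t$ and defines an injective holomorphic mapping $\Phi:\Omega_P\to D$.

If $P(y)\le0$ for some $y\ne0$, then $\zeta\mapsto((\e^{\zeta/m_j}y_j)_j,\I)$ is a non-constant entire curve in $\Omega_P$. This is impossible because $\Phi$ is bounded and injective. So $P>0$ away from the origin, and $P(Z)\ge c|Z|^{2m}$ for small $Z$. By \eqref{trunc}, $|x|^{2m}\le C|W|$ on $\overline D$ near $q$. Therefore $X=X^0+O(|W|^5)$ there.

As $t\to+\infty$ we have $\phi_t\to q$ on the open set $\Phi(\Omega_P)$. By Vitali's theorem this holds locally uniformly on $D$. Along the orbits, the function $w=-1/W$ satisfies $\dot w=1+O(|W|^3)$. It follows first that $w/t\to1$, and then that $w-t$ converges. Likewise $y_j=Z_jw^{1/m_j}$ satisfies $\dot y_j=O(|W|^3)$ and converges. So the injective mappings $\iota_t^{-1}\circ\phi_t$ converge locally uniformly on $D$ to a holomorphic mapping $\Psi$, and $\Psi\circ\Phi=\lim\eta_t=\operatorname{id}$.

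In particular the Jacobian of $\Psi$ is not identically zero, so $\Psi$ is injective and open by Hurwitz's theorem. By \eqref{rhoiota} its image lies in $\overline{\Omega_P}$, hence in $\Omega_P$. Since $\Psi\circ\Phi=\operatorname{id}$, it maps $D$ biholomorphically onto $\Omega_P$. With the Cayley transform we obtain a biholomorphism $f:D_P\to D$.

Finally consider the rotation field $Y=\I(w\partial_w+\sum m_j^{-1}y_j\partial_{y_j})$ of $D_P$. For $s>0$ the linear flow $\psi_s^Y$ maps $\overline{D_P}$ into $D_P$. The field $f_*Y$ is smooth on $\overline D$ by Theorem \ref{reg}, and formula \eqref{conj} holds for $f$. It extends $f$ to a smooth embedding of a neighbourhood of $\overline{D_P}$, which takes $\overline{D_P}$ onto $\overline D$.
\end{proof}

Notice that, as a consequence, the automorphism group of a bounded domain of finite type is never infinite and discrete.

Non-pseudoconvex domains do occur in Theorem \ref{main} as soon as $n\ge3$ (cf.\ \cite{FIK}). For $m_1=m_2=2$ one has the model
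\[|w|^2+|y_1|^4+|y_2|^4-\tfrac32|y_1y_2|^2<1,\]
whose Levi form at the boundary point $y=(1,0)$, $w=0$ is negative in the direction $\partial/\partial y_2$.

\end{document}
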